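\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{{\mathbb T^2}}
\newcommand{\B}{\mathbb B}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sk}{\mathsf k}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\spec}{\operatorname{spec}}

\title{The sharp H\"older threshold for steady-state weak solutions\\
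to the surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unforced SQG equations on the torus with dissipation
$\nu\La^\ga$, $\nu>0$, have a nonzero stationary weak solution with
$\La^{-1}\theta\in C^{0,\alpha}$, $\frac12<\alpha\le1$, if and only if
$\alpha<1$ and $\alpha\le2-\ga$. We also construct nonzero stationary weak
solutions in $\dot H^{-1/2}\cap L^1$ for every $0<\ga\le2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\T=\R^2/(2\pi\Z)^2$, $\La=(-\Delta)^{1/2}$ and $\na^\perp=(-\pa_2,\pa_1)$.
We study real, mean-zero, time-independent solutions of the surface
quasi-geostrophic equations
\begin{equation}\label{sqg}\tag{SQG}
\pa_t\theta+u\cdot\na\theta=-\nu\La^\ga\theta,\qquad u=\na^\perp\La^{-1}\theta,
\end{equation}
where $\nu\ge0$ and $0<\ga\le2$. In terms of the stream function
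$f=\La^{-1}\theta$, the nonlinearity is $\cN(f)=\cN(f,f)$, where
\[
\cN(f,g)=\tfrac12\bigl(\na^\perp f\cdot\na\La g+\na^\perp g\cdot\na\La f\bigr)
=\sum_{\xi,\xi'\in\Z^2}\fn(\xi,\xi')\hat f(\xi)\hat g(\xi')e^{i(\xi+\xi')\cdot x}.
\]
With $\xi\times\xi'=\xi_1\xi_2'-\xi_2\xi_1'$, the symbol satisfies
\begin{equation}\label{n}
\fn(\xi,\xi')=\tfrac12(\xi\times\xi')(|\xi|-|\xi'|),\qquad
|\fn(\xi,\xi')|\le\tfrac12|\xi+\xi'|^2\min(|\xi|,|\xi'|).
\end{equation}
Hence $|\widehat{\cN(f,g)}(\zeta)|\le\frac12|\zeta|^2\|f\|_{\dot H^{1/2}}
\|g\|_{\dot H^{1/2}}$, and $\cN$ extends continuously to
$\dot H^{1/2}\times\dot H^{1/2}$ with values in distributions.

\begin{defn}\label{def}
A mean-zero $\theta\in\dot H^{-1/2}(\T)$ is a \emph{stationary weak solution}
of \eqref{sqg} if $f=\La^{-1}\theta$ satisfies $\cN(f)+\nu\La^{\ga+1}f=0$ in
the sense of distributions.
\end{defn}

This agrees with the commutator formulation in \cite[Definition 1.1]{CKL},
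since both are continuous extensions of the equation for smooth functions.
Our main result is the following.

\begin{thm}\label{main}
Let $\nu\ge0$ and $0<\ga<\frac32$. Given a mean-zero $f_0\in C^\infty(\T)$,
$0<s<\frac12$ and $\ep>0$, there is a stationary weak solution $\theta=\La f$
of \eqref{sqg} with $\|f-f_0\|_{C^s}<\ep$ and
$\sup_\xi|\hat\theta(\xi)|=\infty$, which has the following regularity.
\begin{enumerate}[\rm(i)]
\item If $\ga\le1$, then $f\in C^\alpha$ for all $\alpha<1$. More precisely,
for an absolute constant $B$,
\[
|f(x)-f(y)|\le C_f\,|x-y|\exp\Bigl(B\sqrt{\log\tfrac1{|x-y|}}\Bigr),
\qquad 0<|x-y|\le\tfrac12 .
\]
\item If $1<\ga<\frac32$, then $f\in C^{2-\ga}$.
\end{enumerate}
\end{thm}

\begin{rem}
Cheng, Kwon and Li \cite{CKL} constructed nontrivial stationary weak solutions
with $f\in C^\alpha$ for $\frac12\le\alpha<\min(\frac23,2-\ga)$. To our
knowledge this is the best previous range for the unforced stationary problem
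with $\nu>0$. Theorem \ref{main} replaces $\frac23$ by $1$. For
$1<\ga<\frac32$ it also attains the endpoint $\alpha=2-\ga$, at which $\theta$
lies in the scaling-critical space $B^{1-\ga}_{\infty,\infty}$. By Theorem
\ref{rigid} below, neither exponent can be improved when $\nu>0$.
When $\nu=0$, part (i) applies. In that case there are smooth steady states
such as $\cos x_1$, and the content of the theorem is the approximation of an
arbitrary $f_0$ by solutions for which $\theta$ is not even a measure.
\end{rem}

\begin{rem}
For time-dependent solutions, Buckmaster, Shkoller and Vicol \cite{BSV} proved
non-uniqueness for $\alpha<\min(\frac45,2-\ga)$; see also Isett and Ma
\cite{IM}. For $\nu=0$, Dai, Giri and Radu \cite{DGR} and Isett and Looi
\cite{IL} reached every $\alpha<1$. Their schemes rely on oscillation in time
and do not produce steady states. Results with an external force are given in
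\cite{BHP,DP}. Bru\`e, Jin and Nguyen \cite{BJN} recently proved
non-uniqueness for the inviscid evolution with $\theta\in C_tL^p$ for some
$p>\frac43$. Moduli of continuity close to the Onsager endpoint were obtained
for the 3D Euler equations by Isett \cite{Is}.
\end{rem}

The exponent $\frac23$ in \cite{CKL} comes from the transport error. A plane
wave of frequency $\la$ and velocity amplitude $v$ creates a stress of size
$v^2/\la$, and a background velocity $U$ acting on it leaves an error of size
$|U|v/\la$. We replace plane waves by smooth periodic profiles which are
\emph{exactly} steady in a weak uniform flow:
\begin{equation}\label{tw}
(\na^\perp W+\ell^\perp)\cdot\na\La W=0,\qquad \ell\in\R^2\text{ small}.
\end{equation}
The main point (Proposition \ref{profiles}) is that $\ell$ and the mean stress
of $W$ can be prescribed independently. At each point we match the first to
the existing velocity and the second to the existing error. The leading
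transport error then cancels against the oscillating part of the
self-interaction. The profiles are lattices with three small vortices per cell.

Travelling vortices were used in convex integration by Bru\`e, Colombo and
Kumar \cite{BCK} for the Euler equations, and in \cite{BJN} for SQG. There a
dipole moves quickly and cancels the error on average in time, whereas our
vortices are held at rest by the background flow. The passage from point
vortices to regular solutions follows a well-known strategy; see
\cite{ADPMW,HW} for SQG in the plane.

The next result is the converse of Theorem \ref{main}. Its proof, in Appendix
\ref{appA}, combines a standard bootstrap with the argument for conservation
of the Hamiltonian in \cite{IV}.

\begin{thm}[Sharpness]\label{rigid}
Let $\nu>0$, $0<\ga\le2$ and $\frac12<\alpha\le1$. There is a nonzero
stationary weak solution with $\La^{-1}\theta\in C^{0,\alpha}(\T)$ if and only
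if $\alpha<1$ and $\alpha\le2-\ga$.
\end{thm}

Thus $\ga<\frac32$ is necessary in this H\"older scale. It is not necessary in
the class of Definition \ref{def}, as we show in Appendix \ref{appB}.

\begin{thm}[Full range of dissipation]\label{full}
Let $\nu\ge0$ and $0<\ga\le2$. The stationary weak solutions
$\theta\in\dot H^{-1/2}\cap L^1$ are dense in the space of mean-zero
$L^1(\T)$ functions.
\end{thm}

\begin{rem}
For $0<\ga\le2$, Gismondi and Radu \cite{GR} constructed stationary solutions
in a weaker, paraproduct sense. Their solutions can be taken in $L^p$ for any
$p<\frac43$ but lie below $\dot H^{-1/2}$. They suggested that solutions in
$\dot H^{-1/2}$ should exist for every $\ga$, and Theorem \ref{full} confirms
this for $0<\ga\le2$. The proof uses concentrated shear flows, in the spirit of
Luo \cite{Luo}. At $\ga=2$ it needs a logarithmic gain, an idea used by Zhao
\cite{Zh} for the stationary 3D Navier--Stokes equations.
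\end{rem}

\subsection*{Notations}
We write $\xi^\perp=(-\xi_2,\xi_1)$ and $f=\sum\hat f(\xi)e^{i\xi\cdot x}$, and
$\spec f$ is the support of $\hat f$. The norms $\|\cdot\|_p$ on $\T$ refer to
normalized measure, and
$\|f\|_{\dot H^s}^2=\sum_{\xi\ne0}|\xi|^{2s}|\hat f(\xi)|^2$. For a symbol $m$
we set
\[
T_m(f,g)=\sum_{\xi,\xi'}m(\xi,\xi')\hat f(\xi)\hat g(\xi')e^{i(\xi+\xi')\cdot x}.
\]
The operator $P_{\le\mu}$ has symbol $\chi(\xi/\mu)$, where $\chi$ is real,
smooth, radial, supported in the unit ball, and $\chi(0)=1$. We use the norms
\[
\|g\|_{(\mu)}=\|g\|_\infty+\mu^{-1}\|\na g\|_\infty,\qquad
[f]_\mu=\|\na f\|_{(\mu)}+\|\La f\|_{(\mu)} .
\]
Both are nonincreasing in $\mu$, and the first is submultiplicative. Finally, let
\[
\sigma(\xi)=(\xi_1^2-\xi_2^2,\,2\xi_1\xi_2),\qquad
\tau(\xi)=-\frac{\sigma(\xi)}{|\xi|^4},\qquad
\cD R=\sigma(\na)\cdot R\quad\text{for }R:\T\to\R^2 .
\]
We denote by $\cD^{-1}$ the multiplier with symbol $\tau$. Since
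$|\sigma(\xi)|=|\xi|^2$, we have $\cD\cD^{-1}g=g$ for mean-zero $g$.

\section{Proof of Theorem \ref{main}}
A \emph{relaxed solution} is a pair of real trigonometric polynomials
$f:\T\to\R$ and $R:\T\to\R^2$ such that $f$ has mean zero and
\begin{equation}\label{relax}
\cN(f)+\nu\La^{\ga+1}f=\cD R .
\end{equation}
The right side is the double divergence of a trace-free symmetric tensor, as
in \cite{IM}. We build a sequence of relaxed solutions by repeated use of
Proposition \ref{step}. That proposition loses no power or logarithm of the
frequency, so the frequencies may grow geometrically, as they do for isometric
embeddings in \cite{CDS}. This is what gives the endpoint in (ii).

\subsection*{Parameters}
Let $\eta\in(0,1]$, $k_0\in\Z^2\setminus\{0\}$ and $C_0\ge1$ be the absolute
constants of Propositions \ref{profiles} and \ref{step}. Put
$M_0=\max(400,2C_0/\eta)$.
\begin{itemize}
\item If $\ga\le1$, let $M=\lceil M_0\rceil$ and $N_n=M^n$.
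\item If $1<\ga<\frac32$, fix an integer $N$ with $M:=N^{\ga-1}\ge M_0$, and
let $N_n=N$.
\end{itemize}
In both cases we have, for $n\ge1$,
\begin{equation}\label{Nn}
M\le N_n\le N_{n+1}\le MN_n,\qquad N_{n+1}\ge M^2,\qquad
\frac{N_{n+2}}{N_{n+1}}\,N_{n+1}^{\ga-1}\le M .
\end{equation}
Given $A\ge1$ and a large integer $\la_0$, set
\[
\la_n=N_n\la_{n-1},\qquad v_n=(A\la_1)^{1/2}M^{n-1},\qquad
r_n=v_n^2/\la_n\qquad(n\ge1).
\]
Then $r_1=A$ and $r_{n+1}/r_n=M^2/N_{n+1}$, which equals $M^{1-n}$ or
$N^{2\ga-3}$. So $r_n\le A$, and $r_n\to0$ at least geometrically.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f_0$ is a trigonometric polynomial. Let
$R_0=\cD^{-1}(\cN(f_0)+\nu\La^{\ga+1}f_0)$ and choose $A\ge1$ with
$\|R_0\|_{(1)}\le\eta A$. We construct relaxed solutions $(f_n,R_n)$ with
\begin{equation}\label{ind}
\spec f_n\subset\{|\xi|\le\la_{n+1}/10\},\qquad
[f_n]_{\la_n}\le\eta v_{n+1},\qquad \|R_n\|_{(\la_n)}\le\eta r_{n+1}.
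\end{equation}
For $n=0$ this holds when $\la_0$ is large. Suppose it holds for $n-1$.
Proposition \ref{step} with $(\mu,\la,v)=(\la_{n-1},\la_n,v_n)$ gives a
relaxed solution $(f_n,R_n)$, $f_n=f_{n-1}+w_n$, such that
\begin{itemize}
\item $\spec w_n\subset\{\la_n/2\le|\xi|\le2N_n^{1/2}\la_n\}$;
\item $\la_n\|w_n\|_\infty+[w_n]_{\la_n}\le C_0v_n$ and
$|\widehat{\La w_n}(\la_nk_0)|\ge v_n/C_0$;
\item $\|R_n\|_{(\la_n)}\le C_0\bigl(r_n/N_n+\nu\la_n^{\ga-2}v_n\bigr)$.
\end{itemize}
The first condition in \eqref{ind} holds because
$2N_n^{1/2}\le N_n/10\le N_{n+1}/10$. The second holds because
$(\eta+C_0)v_n\le\eta Mv_n$. For the third,
\[
\frac{\|R_n\|_{(\la_n)}}{r_{n+1}}\le\frac{C_0N_{n+1}}{M^2N_n}
+\frac{C_0\nu}{M^2}\cdot\frac{N_{n+1}\la_n^{\ga-1}}{v_n}
\le\frac\eta2+\frac{C_0\nu}{M^2}\,N_2A^{-1/2}\la_1^{\ga-\frac32},
\]
since $N_{n+1}\la_n^{\ga-1}/v_n$ is nonincreasing by \eqref{Nn}. As
$\ga<\frac32$, the right side is at most $\eta$ for $\la_0$ large,
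independently of $n$. This completes the induction.

We have $\|w_n\|_{\dot H^{1/2}}^2\le\|w_n\|_\infty\|\La w_n\|_\infty\le
C_0^2r_n$. Hence $f_n$ converges in $\dot H^{1/2}$ to some $f$. Since
$R_n\to0$ uniformly, $\theta=\La f$ is a stationary weak solution. The spectra
of $f_0,w_1,w_2,\dots$ are disjoint, so
$|\hat\theta(\la_nk_0)|\ge v_n/C_0\to\infty$. By interpolation,
\[
\|f-f_0\|_{C^s}\lesssim\sum_{n\ge1}v_n\la_n^{s-1}
\le A^{1/2}\sum_{n\ge1}\la_n^{s-\frac12},
\]
which tends to zero as $\la_0\to\infty$.

It remains to estimate $|f(x)-f(y)|$. As $f$ is bounded, we may assume that
$h=|x-y|$ satisfies $\la_{n+1}^{-1}<h\le\la_n^{-1}$ for some $n\ge1$. The
sequence $v_m/\la_m$ decreases by a factor of at least $M$ at each step, so
\[
|f(x)-f(y)|\le h\|\na f_n\|_\infty+2\sum_{m>n}\|w_m\|_\infty
\lesssim hv_{n+1}+\frac{v_{n+1}}{\la_{n+1}}\lesssim v_1hM^n .
\]
In case (i), $M^{n^2/2}\le\la_n\le1/h$, and therefore
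$M^n\le\exp\sqrt{2\log M\,\log(1/h)}$. In case (ii),
$M^n=(\la_n/\la_0)^{\ga-1}\le h^{1-\ga}$.
\end{proof}

\section{Construction of the profiles}\label{sec3}

\subsection{The mean stress}
Let $d=\xi-\xi'$ and $\zeta=\xi+\xi'$. Then $d\times\zeta=2\,\xi\times\xi'$,
$d\cdot\zeta=|\xi|^2-|\xi'|^2$ and
$\sigma(d)^\perp\cdot\sigma(\zeta)=2(d\cdot\zeta)(d\times\zeta)$. It follows
that $\fn(\xi,\xi')=-\sigma(\zeta)\cdot\fb(\xi,\xi')$, that is,
\begin{equation}\label{b}
\cN(f,g)=\cD\,T_\fb(f,g),\qquad
\fb(\xi,\xi')=-\frac{\sigma(\xi-\xi')^\perp}{8(|\xi|+|\xi'|)},
\end{equation}
for smooth mean-zero $f,g$. The \emph{mean stress} of a real, smooth,
mean-zero $W$ is the mean of $T_\fb(W,W)$:
\begin{equation}\label{S}
S(W)=\sum_{k\ne0}\fb(k,-k)|\hat W(k)|^2
=-\frac14\sum_{k\ne0}\frac{\sigma(k)^\perp}{|k|}|\hat W(k)|^2\in\R^2 .
\end{equation}
The purpose of this section is to prove the following.

\begin{prop}\label{profiles}
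There are $\eta\in(0,1]$, $S_*\in\R^2$, $k_0\in\Z^2\setminus\{0\}$ and real
mean-zero functions $W_{Q,\ell}\in C^\infty(\T)$, indexed by $Q,\ell\in\R^2$
with $|Q|,|\ell|\le\eta$, such that:
\begin{enumerate}[\rm(a)]
\item $W_{Q,\ell}$ solves \eqref{tw}, and $S(W_{Q,\ell})=S_*+Q$;
\item each $\hat W_{Q,\ell}(k)$ is smooth in $(Q,\ell)$, and
$|\hat W_{Q,\ell}(k)|+|\na_{Q,\ell}\hat W_{Q,\ell}(k)|\lesssim|k|^{-12}$;
\item $|\hat W_{Q,\ell}(k_0)-\hat W_{0,0}(k_0)|\le\frac12|\hat W_{0,0}(k_0)|$
and $\hat W_{0,0}(k_0)\ne0$.
\end{enumerate}
\end{prop}

The value of $S_*$ will not matter, because $\cD$ annihilates constants.

\subsection{A lattice of point vortices}
For $d_1,d_2>0$ consider the lattice and the three points
\[
L=\{(2d_1m,2d_2n):m,n\in\Z,\ m+n\text{ even}\},\qquad
z_1^*=(d_1,d_2),\quad z_2^*=(d_1,-d_2),\quad z_3^*=0 .
\]
Let $|L|$ be the area of $\R^2/L$. Let $H_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$,
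and let $p_t(y)=\sum_{l\in L}H_t(y_1-l_1)H_t(y_2-l_2)$ be the heat kernel of
$\R^2/L$. Define
\[
G=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\bigl(p_t-|L|^{-1}\bigr)\,dt,\qquad
K=(K^1,K^2)=\int_0^\infty t^{1/2}\sigma(\na)p_t\,dt .
\]
These integrals converge in $L^1(\R^2/L)$ and are smooth outside $L$. On
nonzero frequencies, convolution with $G$ and $K$ has symbol $|k|^{-1}$ and
$-\frac{\sqrt\pi}2\sigma(k)|k|^{-3}$ respectively. The functions $G$ and $K^1$
are even in each variable, and $K^2$ is odd in each variable. Separating the
term $l=0$ of $p_t$, we find near the origin
\begin{equation}\label{split}
G(y)=\frac1{2\pi|y|}+G_\reg(y),\qquad K=K_0+K_\reg,\qquad
K_0(y)=c_0\frac{\sigma(y)}{|y|^3}.
\end{equation}
Here $c_0$ is a constant, and $G_\reg,K_\reg$ are smooth with the same
parities as $G,K$. The term $l=0$ does not contribute to
$(\sigma(\na)p_t)(0)$, so
$K_\reg(0)=\int_0^\infty t^{1/2}(\sigma(\na)p_t)(0)\,dt$.

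\begin{lemm}\label{lattice}
One can choose $d_1,d_2$ so that $(2\pi\Z)^2\subset L$ and
\begin{enumerate}[\rm(a)]
\item $\pa_1\pa_2G(z_1^*)>0$ and $\kappa_1:=K^2(z_1^*)>0$;
\item $\kappa_2:=K^1(z_1^*-z_2^*)-K^1_\reg(0)\ne0$;
\item $\na^2G(z_1^*-z_2^*)$ is invertible.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) This holds for all $d_1,d_2$. By Poisson summation and Jacobi's triple
product, with $\rho=e^{-\pi^2t/4d^2}$,
\[
g^d_t(x):=\sum_{m\in\Z}H_t(x-4dm)=\frac1{4d}\prod_{n\ge1}(1-\rho^{2n})
\Bigl(1+2\rho^{2n-1}\cos\frac{\pi x}{2d}+\rho^{4n-2}\Bigr).
\]
Hence $(g_t^d)'(d)<0$. Since
$p_t(y)=g_t^{d_1}(y_1)g_t^{d_2}(y_2)+g_t^{d_1}(y_1-2d_1)g_t^{d_2}(y_2-2d_2)$,
we get
$\pa_1\pa_2p_t(z_1^*)=2(g_t^{d_1})'(d_1)\,(g_t^{d_2})'(d_2)>0$ for all $t$.

(b) This holds whenever $d_1\ne d_2$. The function
$q_t^d(x)=\sum_m(-1)^mH_t(x-2dm)$ solves the heat equation, and
$p_t(y)-p_t(y+z_1^*-z_2^*)=q_t^{d_1}(y_1)q_t^{d_2}(y_2)$. Gauss's identity
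$\sum_{m\in\Z}(-1)^m\rho^{m^2}=\prod_{n\ge1}\frac{1-\rho^n}{1+\rho^n}$ gives
\[
q_t^d(0)=\frac1{\sqrt{4\pi t}}\prod_{n\ge1}\tanh\frac{nd^2}{2t}>0,\qquad
t\,\pa_t\log q_t^d(0)=-\frac12-\sum_{n\ge1}\frac{nd^2/t}{\sinh(nd^2/t)} .
\]
The last expression is strictly increasing in $d$. Therefore the integrand in
\[
-\kappa_2=\int_0^\infty t^{1/2}q_t^{d_1}(0)\,q_t^{d_2}(0)
\bigl(\pa_t\log q_t^{d_1}(0)-\pa_t\log q_t^{d_2}(0)\bigr)\,dt
\]
has a strict sign.

(c) First let $d_1=d_2$. Rotation by $\pi/2$ preserves $L$ and fixes
$z=z_1^*-z_2^*$ modulo $L$, so $\na^2G(z)$ is a multiple of the identity. Its
trace is
\[
\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\pa_tp_t(z)\,dt
=\frac1{2\sqrt\pi}\int_0^\infty t^{-3/2}p_t(z)\,dt>0 .
\]
By continuity and scaling, (c) holds whenever $d_1/d_2$ is close to $1$. We
take $d_1=\frac\pi{2n_0}$ and $d_2=\frac\pi{2(n_0+1)}$ with $n_0$ a large
integer. Then $(2\pi\Z)^2\subset4d_1\Z\times4d_2\Z\subset L$.
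\end{proof}

Fix this lattice. We place vortices of strengths $\Ga_1,\Ga_2,\Ga_3$ at points
$z_1,z_2,z_3$, always with
\[
\Ga_3=-\Ga_1-\Ga_2,\qquad z_1=z_1^* .
\]
The free variables are $\Ga=(\Ga_1,\Ga_2)$ and $z=(z_2,z_3)$. Define
\[
V_i^0(\Ga,z)=\sum_{j\ne i}\Ga_j\na G(z_i-z_j),\qquad
\Sigma^0(\Ga,z)=\sum_{i\ne j}\Ga_i\Ga_jK(z_i-z_j)+K_\reg(0)\sum_i\Ga_i^2 .
\]

\begin{lemm}\label{points}
We have $V_i^0(\Ga,z^*)=0$ for all $\Ga$ and $i$. There is $\Ga^*$ with
$\Ga_1^*\Ga_2^*\Ga_3^*\ne0$ such that the derivative of
$(\Ga,z)\mapsto(\Sigma^0,V_2^0,V_3^0)$ at $(\Ga^*,z^*)$ is invertible.
\end{lemm}

\begin{proof}
The function $G$ is even and $L$-periodic, and $2(z_i^*-z_j^*)\in L$. Hence
$\na G(z_i^*-z_j^*)=0$ for $i\ne j$, which proves the first claim. In
particular $\pa_\Ga V_i^0=0$ at $z^*$. So it suffices to make
$\pa_\Ga\Sigma^0$ and $\pa_z(V_2^0,V_3^0)$ invertible. By continuity, it is
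enough to check this at $(\Ga_1,\Ga_2,\Ga_3)=(1,-1,0)$ and to choose $\Ga^*$
nearby with $\Ga_3^*\ne0$.

At that point $V_2^0=\na G(z_2-z_1)$ and
$V_3^0=\na G(z_3-z_1)-\na G(z_3-z_2)$. Thus $\pa_z(V_2^0,V_3^0)$ is block
triangular, with diagonal blocks
\[
\na^2G(z_1^*-z_2^*),\qquad
\na^2G(z_1^*)-\na^2G(z_2^*)=2\pa_1\pa_2G(z_1^*)
\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Both are invertible by Lemma \ref{lattice}. Next, since $\sum\Ga_i=0$, we have
$\Sigma^0=2\sum_{i<j}\Ga_i\Ga_j(K(z_i-z_j)-K_\reg(0))$. With
$\kappa_0=K^1(z_1^*)-K_\reg^1(0)$, the parities of $K$ give
\[
\Sigma^0(\Ga,z^*)=2\bigl(\kappa_2\Ga_1\Ga_2-\kappa_0(\Ga_1+\Ga_2)^2,\
\kappa_1(\Ga_2^2-\Ga_1^2)\bigr).
\]
Its Jacobian determinant at $\Ga=(1,-1)$ is $16\kappa_1\kappa_2\ne0$.
\end{proof}

\subsection{One vortex in a weak external field}
Let $\B=\{|x|\le3\}\subset\R^2$ and $X=C(\B)$, and put
\[
I\Theta(x)=\frac1{2\pi}\int_\B\frac{\Theta(x')}{|x-x'|}\,dx' .
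\]
This operator is bounded from $X$ to $C^{1/2}(\B)$, hence compact on $X$. In
polar coordinates,
\[
I\bigl(g(r)e^{im\varphi}\bigr)=e^{im\varphi}\int_0^3\sk_{|m|}(r,r')g(r')r'\,dr',
\qquad
\sk_m(r,r')=\frac1{r_>}\sum_{j\ge0}\alpha_j\alpha_{j+m}
\Bigl(\frac{r_<}{r_>}\Bigr)^{2j+m},
\]
where $r_<=\min(r,r')$, $r_>=\max(r,r')$ and $\alpha_j=4^{-j}\binom{2j}j$.
This follows by expanding
$|1-\rho e^{i\varphi}|^{-1}=(1-\rho e^{i\varphi})^{-1/2}
(1-\rho e^{-i\varphi})^{-1/2}$. The $\alpha_j$ are positive and decreasing, so
\begin{equation}\label{km}
0<\sk_m(r,r')<\sk_1(r,r')\qquad(m\ge2,\ r,r'>0,\ r\ne r').
\end{equation}

Fix a smooth radial $\Theta_*$ with integral $1$ which is constant for
$r\le1$, satisfies $\Theta_*'<0$ for $1<r<2$, and vanishes for $r\ge2$. Let
$\Psi=I\Theta_*$. From $\pa_1\Psi=I\pa_1\Theta_*$ we get
$\Psi'(r)=\int_1^2\sk_1(r,r')\Theta_*'(r')r'dr'<0$ for $r>0$. Consequently
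$\Theta_*=F_*(\Psi)$ for some $F_*\in C^\infty(\R)$ which vanishes on
$(-\infty,\Psi(2)]$ and is constant on $[\Psi(1),\infty)$. The weight
$\omega=F_*'(\Psi)=\Theta_*'/\Psi'$ is positive for $1<r<2$ and zero
elsewhere, and
\begin{equation}\label{PF}
|\Psi'(r)|=\int_1^2\sk_1(r,r')\,\omega(r')\,|\Psi'(r')|\,r'dr' .
\end{equation}

\begin{lemm}\label{core}
There is a smooth map $E\mapsto(\Theta[E],\beta[E])\in X\times\R^2$, defined
near $0\in X$, with $\Theta[0]=\Theta_*$ and the following properties. The
function $\Theta=\Theta[E]$ has integral $1$, is supported in
$\{|x|\le\frac52\}$, and satisfies
\begin{equation}\label{coreeq}
\Theta=F_E\bigl(I\Theta+E-\beta[E]\cdot x\bigr)\quad\text{on }\B
\end{equation}
for some $F_E\in C^\infty(\R)$. If in addition $E$ ranges over a bounded
subset of $C^\infty(\B)$, then so does $\Theta[E]$, and
\begin{equation}\label{beta}
\beta[E]=\int_\B\Theta[E]\,\na E\,dx .
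\end{equation}
\end{lemm}

\begin{proof}
Let $Y=C_c^\infty((\Psi(2),\Psi(1)))$. For
$(\psi,\beta,g)\in X\times\R^2\times Y$ define
\[
\Phi(\psi,\beta,g)=\Bigl(\psi-I[(F_*+g)(\psi)]+\beta\cdot x,\
\int_\B(F_*+g)(\psi)\Bigr)\in X\times\R .
\]
Then $\Phi(\Psi,0,0)=(0,1)$, and the linearization at this point is
\[
\Phi'(\phi,\beta,g)=\Bigl(\phi-I[\omega\phi+g(\Psi)]+\beta\cdot x,\
\int_\B(\omega\phi+g(\Psi))\Bigr).
\]
We claim that $\Phi'$ is onto. The map $\phi\mapsto\Phi'(\phi,0,0)$ is a
compact perturbation of $\phi\mapsto(\phi,0)$, so its range is closed and has
finite codimension. The range of $\Phi'$ is therefore closed. Suppose it is
annihilated by $(\varrho,c)$, where $\varrho$ is a finite signed measure on
$\B$ and $c\in\R$. Put $h=I\varrho-c\in L^{3/2}(\B)$. Varying $\phi$, $g$ and
$\beta$ separately gives
\begin{equation}\label{ann}
d\varrho=\omega h\,dx,\qquad \int_\B g(\Psi)h\,dx=0\quad(g\in Y),\qquad
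\int_\B x\,d\varrho=0 .
\end{equation}
Thus $h=I(\omega h)-c$. This shows first that $h\in L^6$ and then that $h$ is
continuous. Let $h_m(r)$ be its angular Fourier coefficients. The second
identity in \eqref{ann} says that $h_0=0$ on $[1,2]$. For $m\ne0$,
\[
h_m(r)=\int_1^2\sk_{|m|}(r,r')\,\omega(r')\,h_m(r')\,r'dr' .
\]
We now use the Perron--Frobenius argument familiar from the nondegeneracy of
ground states (see e.g.\ \cite{FLS}). Let $|m|\ge2$. If $|h_m|/|\Psi'|$ had a
positive maximum on $[1,2]$, then \eqref{km} and \eqref{PF} would give a
contradiction at the maximum point. So $h_m=0$ on $[1,2]$. Next let $\tilde h$
be the real or imaginary part of $h_1$, and let
$t=\max_{[1,2]}\tilde h/|\Psi'|$. The function $t|\Psi'|-\tilde h$ solves the
equation with $m=1$, is nonnegative on $[1,2]$, and vanishes at one point
there. Since $\sk_1\omega>0$, it vanishes on all of $[1,2]$.

We conclude that $h=e\cdot\na\Psi$ on $\{1\le r\le2\}$ for some $e\in\R^2$, so
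that $d\varrho=e\cdot\na\Theta_*\,dx$. The third identity in \eqref{ann} gives
$e=0$. Hence $\varrho=0$, and then $c=-h_0=0$. This proves the claim.

By finite codimension, $\Phi'$ is still onto when $Y$ is replaced by a suitable
finite-dimensional subspace $Y_0$. On $X\times\R^2\times Y_0$ the map $\Phi$ is
smooth, and the kernel of $\Phi'$ is finite-dimensional. The implicit function
theorem gives a smooth bounded map $E\mapsto(\psi,\beta,g)$ near $E=0$, with
value $(\Psi,0,0)$ at $0$, such that $\Phi(\psi,\beta,g)=(E,1)$. Set
$F_E=F_*+g$ and $\Theta[E]=F_E(\psi)$. For small $E$ we have $\psi<\Psi(2)$ on
$\{\frac52\le|x|\le3\}$, which gives the support property.

Let $E$ be smooth. By \eqref{coreeq}, $\Theta\in C^{1/2}$. The Riesz potential
$I$ maps $C^{j+1/2}$ functions supported in $\{|x|\le\frac52\}$ boundedly into
$C^{j+3/2}(\B)$. So \eqref{coreeq} bounds all derivatives of $\Theta$ by
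induction. Finally, $\Theta\na\psi=F_E(\psi)\na\psi$ is the gradient of a
compactly supported function, and $\int\Theta\,\na I\Theta=0$ because $\na I$
is skew-symmetric. Integrating $\Theta\na\psi=\Theta(\na I\Theta+\na E-\beta)$
gives \eqref{beta}.
\end{proof}

\subsection{Matching the drift and the stress}
\begin{proof}[Proof of Proposition \ref{profiles}]
Write $(G_{ij},K_{ij})=(G,K)$ for $i\ne j$ and
$(G_{ii},K_{ii})=(G_\reg,K_\reg)$. We work with parameters
$(\delta,\ell,\Ga,z)$ near $(0,0,\Ga^*,z^*)$. For now $\delta$ may have either
sign.

\smallskip
\noindent\emph{Step 1: the shapes of the vortices.}
For $\Theta_1,\Theta_2,\Theta_3\in X$, $y$ near $0$ and $x\in\B$, put
\begin{align*}
h_i(y)&=\ell\cdot y+\sum_{j=1}^3\Ga_j\int_\B
G_{ij}(z_i-z_j+y-\delta x')\,\Theta_j(x')\,dx',\\
E_i(x)&=\frac\delta{\Ga_i}\bigl(h_i(\delta x)-h_i(0)\bigr)
=\frac{\delta^2}{\Ga_i}\int_0^1x\cdot(\na h_i)(t\delta x)\,dt .
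\end{align*}
Thus $E_i$ is $\delta^2$ times a smooth $X$-valued function of the parameters
and the $\Theta_j$. Consider the system $\Theta_i-\Theta[E_i]=0$, $i=1,2,3$.
At $\delta=0$ it is solved by $\Theta_i=\Theta_*$, and its derivative in
$(\Theta_1,\Theta_2,\Theta_3)$ is the identity. So it has a solution in $X^3$
which is smooth in the parameters and satisfies
$\Theta_i=\Theta_*+O(\delta^2)$. The corresponding $E_i$ are bounded in
$C^\infty(\B)$. By Lemma \ref{core} so are the $\Theta_i$, and
$\beta[E_i]=\delta^2V_i/\Ga_i$, where
\[
V_i=\ell+\sum_j\Ga_j\iint\na G_{ij}\bigl(z_i-z_j+\delta(x-x')\bigr)
\Theta_i(x)\Theta_j(x')\,dx\,dx' .
\]
The $V_i$ are smooth in the parameters, and $V_i=\ell+V_i^0$ at $\delta=0$.
Since $\na G_{ij}=\na G_{ji}$ is odd and $\sum\Ga_i=0$,
\begin{equation}\label{sumV}
\Ga_1V_1+\Ga_2V_2+\Ga_3V_3=0 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the periodic function.}
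For small $\delta>0$ the discs $z_i+l+\delta\B$, $l\in L$, are disjoint.
Extend $\Theta_i$ by zero and set
\[
\vartheta(y)=\sum_{i=1}^3\sum_{l\in L}\frac{\Ga_i}{\delta^2}\,
\Theta_i\Bigl(\frac{y-z_i-l}\delta\Bigr),\qquad W=\La^{-1}\vartheta .
\]
The function $\vartheta$ is smooth and nonzero. It has mean zero and is
$L$-periodic, so it is defined on $\T$. By \eqref{split},
\[
W(z_i+\delta x)+\ell\cdot(z_i+\delta x)
=\frac{\Ga_i}\delta\,(I\Theta_i+E_i)(x)+\text{const},\qquad x\in\B .
\]
Suppose that $V_2=V_3=0$. Then all $\beta[E_i]$ vanish, by \eqref{sumV}. By
\eqref{coreeq}, $\vartheta$ is a smooth function of $W+\ell\cdot y$ on each
disc. Its support lies in the interiors of the discs. Hence $W$ solves
\eqref{tw}.

\smallskip
\noindent\emph{Step 3: the stress.}
By \eqref{S} and the symbol of $K$, we have $S(W)=c_L\Sigma^\perp$, where
$c_L=(2\sqrt\pi|L|)^{-1}$ and
$\Sigma=\iint_{(\R^2/L)^2}K(y-y')\vartheta(y)\vartheta(y')\,dy\,dy'$. By
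\eqref{split},
\[
\Sigma=\sum_i\frac{\Ga_i^2}\delta\iint K_0(x-x')\Theta_i(x)\Theta_i(x')
+\sum_{i,j}\Ga_i\Ga_j\iint K_{ij}\bigl(z_i-z_j+\delta(x-x')\bigr)
\Theta_i(x)\Theta_j(x').
\]
The first integral is a bounded quadratic form on $X$. It vanishes at the
radial function $\Theta_*$, because rotation by $\pi/2$ changes the sign of
$K_0$. It is therefore a smooth function of the parameters of size
$O(\delta^2)$. So the formula defines $\Sigma$ as a smooth function on a full
neighbourhood of $(0,0,\Ga^*,z^*)$, and $\Sigma=\Sigma^0$ at $\delta=0$.

Let $S_*=c_L\Sigma^0(\Ga^*,z^*)^\perp$. By Lemma \ref{points} and the implicit
function theorem, the system
\[
c_L\Sigma^\perp=S_*+Q,\qquad V_2=V_3=0
\]
determines $(\Ga,z)$ as a smooth function of $(\delta,Q,\ell)$ near $0$. We now
fix one small $\delta>0$. This gives functions $W_{Q,\ell}$ satisfying (a),
for $(Q,\ell)$ in a closed ball centred at $0\in\R^4$.

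\smallskip
\noindent\emph{Step 4: the Fourier coefficients.}
The $W_{Q,\ell}$ are bounded in $C^\infty(\T)$, so
$|\hat W_{Q,\ell}(k)|\lesssim_j|k|^{-j}$ for every $j$. The coefficient
vanishes unless $k\ne0$ belongs to the dual lattice of $L$. In that case it
equals
\[
\frac1{|L||k|}\sum_j\Ga_j\int_\B e^{-ik\cdot(z_j+\delta x)}\Theta_j(x)\,dx,
\]
whose $C^2$ norm in $(Q,\ell)$ is $O(|k|)$. The interpolation inequality
$\|c\|_{C^1}\lesssim\|c\|_{C^0}^{1/2}\|c\|_{C^2}^{1/2}$ gives (b). Since
$W_{0,0}\ne0$, there is $k_0$ for which (c) holds once $\eta$ is small.
\end{proof}

\section{The increment and the error estimates}
The profiles are now fixed. All implicit constants in this section are
absolute.

\begin{prop}\label{step}
There is an absolute constant $C_0\ge1$ with the following property. Let
$\nu\ge0$, $0<\ga\le2$ and $v,\mu>0$, and let $\la$ be an integer with
$N:=\la/\mu\ge C_0$. Let $(f,R)$ be a relaxed solution with
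\begin{equation}\label{hyp}
\spec f\subset\{|\xi|\le\la/10\},\qquad [f]_\mu\le\eta v,\qquad
\|R\|_{(\mu)}\le\eta v^2/\la .
\end{equation}
Then there is a relaxed solution $(f+w,\tilde R)$ such that
$\spec w\subset\{\la/2\le|\xi|\le2N^{1/2}\la\}$ and
\begin{gather}
\la\|w\|_\infty+[w]_\la\le C_0v,\qquad
|\widehat{\La w}(\la k_0)|\ge v/C_0,\label{west}\\
\|\tilde R\|_{(\la)}\le C_0\Bigl(\frac{v^2}{N\la}+\nu\la^{\ga-2}v\Bigr).
\label{Rest}
\end{gather}
\end{prop}

Write $e_k(x)=e^{i\la k\cdot x}$. We need an elementary version of the
microlocal lemmas in \cite{IV,IM}.

\begin{lemm}[Freezing the symbol]\label{freeze}
Let $k,k'\in\Z^2$ and $N=\la/\mu\ge1$. Let $m$ be positively homogeneous of
degree $d$, with $C^6$ norm at most $A_m$ on
$\{|\xi-k|\le\frac15,\ |\xi'-k'|\le\frac15\}$. If $a,a'$ have spectra in
$\{|\xi|\le\la/10\}$, then
\[
\bigl\|T_m(ae_k,a'e_{k'})-\la^dm(k,k')\,aa'e_{k+k'}\bigr\|_{(\la)}
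\lesssim A_m(1+|k+k'|)\,\frac{\la^d}N\,\|a\|_{(\mu)}\|a'\|_{(\mu)} .
\]
\end{lemm}

\begin{proof}
Multiply $m(k+\xi,k'+\xi')$ by a fixed cutoff which equals $1$ for
$|\xi|,|\xi'|\le\frac1{10}$ and is supported in $|\xi|,|\xi'|<\frac15$. The
inverse Fourier transform $\mathcal K$ of the product on $\R^4$ satisfies
$|\mathcal K(y,y')|\lesssim A_m(1+|y|+|y'|)^{-6}$ and
$\iint\mathcal K=m(k,k')$. The function to be estimated is
$\la^de_{k+k'}Z$, where
\[
Z(x)=\iint\mathcal K(y,y')\bigl(a(x-y/\la)\,a'(x-y'/\la)-a(x)a'(x)\bigr)\,dy\,dy' .
\]
Normalize $\|a\|_{(\mu)}=\|a'\|_{(\mu)}=1$. The mean value theorem gives
$\|Z\|_\infty\lesssim A_m\mu/\la$. Differentiating the two products separately
gives $\|\na Z\|_\infty\lesssim A_m\mu$. Thus $\|Z\|_{(\la)}\lesssim A_m/N$,
while $\|e_{k+k'}\|_{(\la)}=1+|k+k'|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $r=v^2/\la$ and
\[
Q(x)=-R(x)/r,\qquad \ell(x)=\na f(x)/v,\qquad c_k(x)=\hat W_{Q(x),\ell(x)}(k).
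\]
By \eqref{hyp}, $\|Q\|_{(\mu)},\|\ell\|_{(\mu)}\le\eta$, so $c_k$ is well
defined. Below, $k,k',j$ range over $\Z^2\setminus\{0\}$. Let
$a_k=P_{\le\la/10}c_k$ for $|k|\le N^{1/2}$, and $a_k=0$ otherwise. Define
\[
w=\sum_kw_k,\qquad w_k=\frac v\la\,a_ke_k .
\]
Since $a_{-k}=\overline{a_k}$, this is a real trigonometric polynomial. It has
the required spectrum.

Proposition \ref{profiles}(b) and the chain rule give
$\|c_k\|_{(\mu)}\lesssim|k|^{-12}$. For $|k|\le N^{1/2}$ we have
$\|a_k-c_k\|_{(\la)}\lesssim\la^{-1}\|\na c_k\|_\infty$. For $|k|>N^{1/2}$ we
have $|k|^{-2}\le N^{-1}$. Therefore
\begin{equation}\label{ak}
\|a_k\|_{(\mu)}+\|c_k\|_{(\mu)}+N\|a_k-c_k\|_{(\la)}\lesssim|k|^{-10}.
\end{equation}
In each use of Lemma \ref{freeze} below,
$A_m\lesssim(1+|k|)^2(1+|k'|)^2$. By \eqref{ak}, all the resulting sums over
$k,k'$ are bounded by absolute constants.

Let $m(\xi)$ be smooth outside the origin and homogeneous of degree $d\le1$.
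Lemma \ref{freeze} with $a'=1$ and $k'=0$ gives
\begin{equation}\label{lin}
\|m(-i\na)w\|_{(\la)}\le C_m\la^{d-1}v .
\end{equation}
Taking $m=1$, $i\xi$ and $|\xi|$ proves the first bound in \eqref{west}. If
$C_0\ge|k_0|^2$, then $\widehat{\La w}(\la k_0)$ is $v|k_0|$ times the mean of
$c_{k_0}$. So Proposition \ref{profiles}(c) gives the second bound.

We set $\tilde R=R_M+R_T+R_N+R_D$, where
\begin{align*}
R_M&=R-rS_*+\sum_kT_\fb(w_k,w_{-k}),&
R_N&=\cD^{-1}(\na^\perp w\cdot\na\La f),\\
R_T&=\cD^{-1}\Bigl(\sum_{k+k'\ne0}\cN(w_k,w_{k'})+\na^\perp f\cdot\na\La w\Bigr),&
R_D&=\nu\,\cD^{-1}\La^{\ga+1}w .
\end{align*}
These are real trigonometric polynomials, and $\cD^{-1}$ is applied only to
mean-zero functions. By \eqref{b} and $\cD S_*=0$, the pair $(f+w,\tilde R)$
solves \eqref{relax}. In the rest of the proof, $O(\cdot)$ refers to the norm
$\|\cdot\|_{(\la)}$.

\medskip
\noindent\texttt{Mismatch error.}
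The symbol $\fb$ has degree one and is smooth where $\xi,\xi'\ne0$. By Lemma
\ref{freeze}, \eqref{ak} and Proposition \ref{profiles}(a),
\[
\sum_kT_\fb(w_k,w_{-k})=r\sum_k\fb(k,-k)|c_k|^2+O(r/N)=r(S_*+Q)+O(r/N).
\]
Since $rQ=-R$, we get $R_M=O(r/N)$.

\medskip
\noindent\texttt{Transport and oscillation error.}
If $k+k'\ne0$, then $|\xi+\xi'|\ge\frac35$ on the set in Lemma \ref{freeze}.
So the lemma applies to the degree one symbol $\tau(\xi+\xi')\fn(\xi,\xi')$.
Together with \eqref{ak} it gives
\[
\cD^{-1}\sum_{k+k'\ne0}\cN(w_k,w_{k'})
=r\sum_j\tau(j)e_j\sum_{k+k'=j}\fn(k,k')c_kc_{k'}+O(r/N).
\]
Next, $\na^\perp f=v\ell^\perp$ has spectrum in $\{|\xi|\le\la/10\}$. We apply
the lemma at the frequencies $(0,j)$ to the degree zero symbols
$i\tau(\xi+\xi')\,\xi'_p|\xi'|$, $p=1,2$, with the components of $\ell^\perp$
as first argument. This gives
\[
\cD^{-1}(\na^\perp f\cdot\na\La w)
=r\sum_j\tau(j)e_j\;i(\ell^\perp\cdot j)|j|\,c_j+O(r/N).
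\]
For each $x$, the $j$th Fourier coefficient of the equation \eqref{tw} for
$W_{Q(x),\ell(x)}$ is
\[
\sum_{k+k'=j}\fn(k,k')c_k(x)c_{k'}(x)+i\bigl(\ell(x)^\perp\cdot j\bigr)|j|\,c_j(x)=0 .
\]
The two leading terms therefore cancel identically, and $R_T=O(r/N)$.

\medskip
\noindent\texttt{Nash error.}
We have $R_N=\sum_jT_m(\La f,w_j)$ with $m=(\xi\times\xi')\tau(\xi+\xi')$. This
symbol has degree zero, and $m(0,j)=0$. Since $\|\La f\|_{(\mu)}\le v$, Lemma
\ref{freeze} gives $R_N=O(r/N)$.

\medskip
\noindent\texttt{Dissipation error.}
The symbol $\tau(\xi)|\xi|^{\ga+1}$ has degree $\ga-1\le1$. By \eqref{lin},
$R_D=O(\nu\la^{\ga-2}v)$, uniformly for $0<\ga\le2$.

\medskip
The four bounds together give \eqref{Rest}.
\end{proof}

\appendix
\section{Sharpness of the exponents}\label{appA}
\begin{proof}[Proof of Theorem \ref{rigid}]
If $\frac12<\alpha<1$ and $\alpha\le2-\ga$, then $\ga<\frac32$, and Theorem
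\ref{main} provides a nonzero solution. For the converse, let $\theta=\La f$
be a stationary weak solution.

Suppose first that $f$ is Lipschitz. Then $\theta,\na f\in L^3$ and
$\cN(f)=\na\cdot(\theta\na^\perp f)$. Testing the equation with $e^{t\Delta}f$
and letting $t\to0$ gives
\[
\nu\|f\|_{\dot H^{(\ga+1)/2}}^2
=\lim_{t\to0}\frac1{(2\pi)^2}\int_\T\theta\,\na^\perp f\cdot\na e^{t\Delta}f\,dx=0 .
\]
Hence $f=0$.

Now suppose that $f\in C^\alpha$, where $\frac12<\alpha<1$ and
$d:=\alpha+\ga-2>0$. Let $g_i=\Delta_if$, $i\ge0$, be the Littlewood--Paley
pieces, with spectra in $\{2^{i-1}\le|\xi|\le2^{i+1}\}$. Fix $j$ and put
$g=\sum_{i\le j+10}g_i$. By frequency localization and \eqref{b},
\[
\Delta_j\cN(f)=\Delta_j\na\cdot(\La g\,\na^\perp g)
+\sum_{\substack{\max(i,i')>j+10\\|i-i'|\le3}}\Delta_j\cD\,T_\fb(g_i,g_{i'}).
\]
We have $\|g_i\|_\infty\lesssim2^{-i\alpha}$ and
$\|\La g\|_\infty+\|\na g\|_\infty\lesssim2^{j(1-\alpha)}$. The symbol $\fb$
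has degree one and is smooth on products of annuli. So for $|i-i'|\le3$, a
kernel estimate gives
$\|T_\fb(g_i,g_{i'})\|_\infty\lesssim2^i\|g_i\|_\infty\|g_{i'}\|_\infty$.
Therefore
\[
\nu2^{j(\ga+1)}\|g_j\|_\infty\lesssim\|\Delta_j\cN(f)\|_\infty
\lesssim2^{j(3-2\alpha)}+2^{2j}\sum_{i>j}2^{i(1-2\alpha)}
\lesssim2^{j(3-2\alpha)} .
\]
This says that $f\in B^{\alpha+d}_{\infty,\infty}$. The same argument, started
from any exponent in $[\alpha,1)$, gains at least $d$. After finitely many
steps, $f\in B^s_{\infty,\infty}$ for some $s>1$. So $f$ is Lipschitz, and
$f=0$.
\end{proof}

\section{Dissipation up to the full Laplacian}\label{appB}
Throughout this appendix $\nu\ge0$ and $0<\ga\le2$.

\begin{lemm}\label{shear}
Let $f,a$ be real trigonometric polynomials, $k\in\Z^2\setminus\{0\}$,
$e=k/|k|$ and $\ep>0$. There are real trigonometric polynomials $w$ (of mean
zero) and $E$ such that
\begin{gather*}
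\cN(f+w)-\cN(f)+\nu\La^{\ga+1}w=\cD\bigl(-\tfrac14a^2\sigma(e)^\perp+E\bigr),\\
\|E\|_1+\|\La w\|_1\le\ep,\qquad \|w\|_{\dot H^{1/2}}\le2\|a\|_2 .
\end{gather*}
\end{lemm}

\begin{proof}
Let $\Phi_J(t)=\sum_{|j|<J}(1-|j|/J)e^{ijt}$ be the Fej\'er kernel, which is
nonnegative and has mean $1$. For integers $\la,J\ge2$ define the mean-zero
function $g$ by
\[
\La g(x)=c\,\bigl(\Phi_J(\la k\cdot x)-1\bigr),\qquad
c=\Bigl(\sum_{0<|j|<J}\frac{(1-|j|/J)^2}{\la|k||j|}\Bigr)^{-1/2}.
\]
Then $\|g\|_{\dot H^{1/2}}=1$ and $\|\La g\|_1\le2c$. For fixed $\la$, we have
$c\to0$ as $J\to\infty$. Put $w=ag$.

Below, $\xi,\xi'\in\spec g\subset\la k\Z\setminus\{0\}$ and $p,p'\in\spec a$.
We take $\la\ge10\max|p|$. Implicit constants may depend on $f,a,k,\ga,\nu$,
but not on $\la$ or $J$. The frequencies $\xi+p$ are distinct and nonzero, and
$|\xi+p|\le2|\xi|$. Hence $w$ has mean zero and
$\|w\|_{\dot H^{1/2}}\le2\|a\|_2$. By H\"older's inequality,
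\begin{equation}\label{g43}
\|g\|_2\le\|\hat g\|_{\ell^{4/3}}\le\Bigl(\sum_\xi|\xi|^{-2}\Bigr)^{1/4}
\|g\|_{\dot H^{1/2}}\lesssim\la^{-1/2}.
\end{equation}

We split $\cN(w)$ according to whether $\zeta=\xi+\xi'$ vanishes. By
\eqref{b}, the part with $\zeta=0$ is $\cD$ applied to
\[
\sum_\xi|\hat g(\xi)|^2\sum_{p,p'}\fb(\xi+p,-\xi+p')\,
\hat a(p)\hat a(p')e^{i(p+p')\cdot x}.
\]
The gradient of $\fb$ is bounded, and
$\fb(\xi,-\xi)=-\frac14|\xi|\sigma(e)^\perp$. So this sum equals
$-\frac14a^2\sigma(e)^\perp+E_1$ with
$\|E_1\|_\infty\lesssim\|g\|_2^2\lesssim\la^{-1}$.

Let $E_2$ be $\cD^{-1}$ applied to the part with $\zeta\ne0$. Since
$\xi\times\xi'=0$, its symbol satisfies
\[
|\tau(\zeta+p+p')\,\fn(\xi+p,\xi'+p')|
\le\frac{|(\xi+p)\times(\xi'+p')|}{2|\zeta+p+p'|}
\lesssim\frac{|\xi|+|\xi'|}{|\zeta|}
\le1+\frac{2|\xi|^{1/2}|\xi'|^{1/2}}{|\zeta|}.
\]
We apply Plancherel's theorem for each of the finitely many pairs $(p,p')$. We
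use Young's inequality for the first term and the Cauchy--Schwarz inequality
for the second. This gives
\[
\|E_2\|_2\lesssim\|\hat g\|_{\ell^{4/3}}^2
+\Bigl(\sum_{\zeta\in\la k\Z\setminus\{0\}}|\zeta|^{-2}\Bigr)^{1/2}
\|g\|_{\dot H^{1/2}}^2\lesssim\la^{-1}.
\]

By \eqref{n} and \eqref{g43}, the term $E_3=2\cD^{-1}\cN(f,w)$ satisfies
$\|E_3\|_2\lesssim\|w\|_2\lesssim\la^{-1/2}$.

Finally let $E_4=\nu\cD^{-1}\La^{\ga+1}w$. Because $\ga\le2$, the symbols
$\tau(\xi)|\xi|^{\ga+1}$ and $|\xi|$ have bounded gradients on
$\{|\xi|\ge1\}$. Hence
\[
\|E_4+\nu\sigma(e)\,a\La^{\ga-1}g\|_2+\|\La w-a\La g\|_2
\lesssim\|g\|_2\lesssim\la^{-1/2}.
\]
On mean-zero functions, $\La^{\ga-2}$ is either the identity or convolution
with an integrable kernel. So $\|\La^{\ga-1}g\|_1\lesssim\|\La g\|_1\le2c$.

With $E=E_1+E_2+E_3+E_4$ we have shown that
$\|E\|_1+\|\La w\|_1\lesssim\la^{-1/2}+c$. Choose first $\la$ and then $J$
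large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Let $(f,R)$ be a relaxed solution and let $\ep>0$. Let $e^{(1)},\dots,e^{(4)}$
be the unit vectors in the directions $(1,0)$, $(0,1)$, $(1,1)$, $(1,-1)$. The
vectors $\sigma(e^{(i)})^\perp$ are $(0,\pm1)$ and $(\pm1,0)$. Hence
\[
R=\frac14\sum_{i=1}^4\rho_i\,\sigma(e^{(i)})^\perp,\qquad
\rho_i=4\max\bigl(R\cdot\sigma(e^{(i)})^\perp,0\bigr).
\]
Let $a_i$ be a symmetric partial Fourier sum of $\sqrt{\rho_i}$. Then
$\|a_i\|_2\le2\|R\|_1^{1/2}$, and $\|\rho_i-a_i^2\|_1$ can be made arbitrarily
small. Apply Lemma \ref{shear} to $(a_i,e^{(i)})$ for $i=1,\dots,4$ in turn,
updating $f$ each time. This yields a relaxed solution $(\tilde f,\tilde R)$
with
\[
\|\tilde R\|_1+\|\La(\tilde f-f)\|_1\le\ep,\qquad
\|\tilde f-f\|_{\dot H^{1/2}}\le16\|R\|_1^{1/2}.
\]

Now start from any real mean-zero trigonometric polynomial $f_0$, with
$R_0=\cD^{-1}(\cN(f_0)+\nu\La^{\ga+1}f_0)$. Iterate, using $4^{-n}\ep$ in place
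of $\ep$ at step $n\ge1$. Then $R_n\to0$ in $L^1$, the sequence $f_n$
converges in $\dot H^{1/2}$, and $\La f_n$ converges in $L^1$. The limit
$\theta=\lim\La f_n\in\dot H^{-1/2}\cap L^1$ is a stationary weak solution with
$\|\theta-\La f_0\|_1\le\ep$. The functions $\La f_0$ are dense among mean-zero
$L^1$ functions, so the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADPMW} W. Ao, J. D\'avila, M. del Pino, M. Musso and J. Wei.
Travelling and rotating solutions to the generalized inviscid surface
quasi-geostrophic equation. arXiv:2008.12911.

\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar.
Flexibility of two-dimensional Euler flows with integrable vorticity.
arXiv:2408.07934.

\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen.
Flexibility for the SQG equation with an $L^{4/3+}$ active scalar.
arXiv:2608.16641.

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol.
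Nonuniqueness of weak solutions to the SQG equation.
\emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{BHP} A. Bulut, M. K. Huynh and S. Palasek.
Non-uniqueness up to the Onsager threshold for the forced SQG equation.
arXiv:2310.12947.

\bibitem{CKL} X. Cheng, H. Kwon and D. Li.
Non-uniqueness of steady-state weak solutions to the surface quasi-geostrophic
equations. \emph{Comm. Math. Phys.} 388 (2021); arXiv:2007.09591.

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr.
$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings.
In \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012.

\bibitem{DGR} M. Dai, V. Giri and R.-O. Radu.
An Onsager-type theorem for SQG. arXiv:2407.02582.

\bibitem{DP} M. Dai and Q. Peng.
Non-unique stationary solutions of forced SQG. arXiv:2302.03283.

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre.
Uniqueness of radial solutions for the fractional Laplacian.
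\emph{Comm. Pure Appl. Math.} 69 (2016).

\bibitem{GR} N. Gismondi and A. F. Radu.
Intermittent solutions of the stationary 2D surface quasi-geostrophic equation.
arXiv:2510.16583.

\bibitem{HW} Z. Hassainia and M. H. Wheeler.
Multipole vortex patch equilibria for active scalar equations.
arXiv:2103.06839.

\bibitem{Is} P. Isett.
On the endpoint regularity in Onsager's conjecture. \emph{Anal. PDE} 17 (2024).

\bibitem{IL} P. Isett and S. Looi.
A proof of Onsager's conjecture for the SQG equation. arXiv:2407.02578.

\bibitem{IM} P. Isett and A. Ma.
A direct approach to nonuniqueness and failure of compactness for the SQG
equation. \emph{Nonlinearity} 34 (2021); arXiv:2007.03078.

\bibitem{IV} P. Isett and V. Vicol.
H\"older continuous solutions of active scalar equations.
\emph{Ann. PDE} 1 (2015).

\bibitem{Luo} X. Luo.
Stationary solutions and nonuniqueness of weak solutions for the Navier--Stokes
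equations in high dimensions. \emph{Arch. Ration. Mech. Anal.} 233 (2019).

\bibitem{Zh} X. Zhao.
Compactly supported finite-energy stationary solutions of the three-dimensional
Navier--Stokes equations. arXiv:2608.17383.
\end{thebibliography}

\end{document}
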